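\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ol}{\overline}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
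\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[The inverse conductivity problem with one measurement]
{The inverse conductivity problem with one measurement:\\
failure of local uniqueness in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that local uniqueness fails for the inverse conductivity problem with one measurement in every dimension $N\ge 3$. In this problem, an inclusion of known constant conductivity has to be recovered from the boundary voltage produced by a single current. For an open and dense set of currents, we construct a real-analytic inclusion, diffeomorphic to a ball, that can be deformed without any change in the voltage. We also find all the nearby smooth inclusions with that voltage. They depend on an arbitrary small function on an $(N-2)$-dimensional sphere and on one real number. The linearized problem is adjoint to an oblique derivative problem with tangencies. By drilling thin tunnels, we make all the tangencies of one type, which is impossible in the plane. We then displace the interface along the current lines. This turns the linearized operator into a degenerate positive one, which we invert by weighted estimates in Sobolev spaces.
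\end{abstract}

\keywords{Inverse conductivity problem, single measurement, local uniqueness, tangential oblique derivative problem}
\subjclass[2020]{35R30, 35R35, 35J25, 58C15}

\maketitle

\section{Introduction}

Fix a bounded domain $\Om\subset\RR^N$ with $C^\infty$ boundary and a positive constant $k\ne 1$. By an \textit{inclusion} we mean a domain $D$, with $\ol D\subset\Om$, whose boundary is a connected $C^\infty$ hypersurface. In particular, $\Om\setminus\ol D$ is connected. A \textit{current} is an element $g$ of the space $L^2_\diamond(\pa\Om)$ of square integrable functions with zero mean. We set $\sigma_D=1+(k-1)\chi_D$ and let $u\in H^1(\Om)$ be the solution of
\begin{equation}\label{direct}
\dv(\sigma_D\na u)=0 \ \mbox{ in } \ \Om,\qquad \pa_\nu u=g \ \mbox{ on } \ \pa\Om,\qquad \int_{\pa\Om}u\,dS=0 .
\end{equation}
The \textit{inverse conductivity problem with one measurement} asks to recover $D$ from the voltage
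$$
M_g(D)=u|_{\pa\Om}
$$
produced by one given current $g\neq0$. It models the search for a buried body by a single electrical experiment. The unknown surface and the datum both depend on $N-1$ variables, so the problem is formally determined.

Isakov \cite{Is1} proved that the voltages produced by all currents determine $D$. With one current, global uniqueness is known for special shapes, such as convex polyhedra under suitable assumptions \cite{FI,BFS} and balls \cite{KS}. Points of high curvature are studied in \cite{LTY}. Recently, Harrach \cite{Hr} showed that a generic current in $L^2_\diamond(\pa\Om)$ distinguishes any two conductivities that are piecewise polynomial on polyhedral subdivisions; see \cite{ASS} for finite-dimensional classes. It is also known that non-uniqueness forces parts of the interfaces to be analytic \cite{AI,ACS}, and this leads to uniqueness for generic interfaces \cite{Al}.

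For general smooth shapes, the basic question is that of \textit{local uniqueness}: is $D$ isolated among the inclusions with the same voltage? Local stability was investigated in \cite{FG,BF,BFI}. For $N=2$, Alessandrini, Isakov and Powell \cite{AIP} proved local uniqueness when $\na u$ has index zero along $\pa\Om$, a condition that can be ensured by the choice of the boundary datum. Their argument is confined to the plane. To our knowledge, the question has remained open for $N\ge3$; we refer to \cite[Chapter 4]{Is2} for an account of the subject. The connectedness of $\pa D$ matters here. Without it, concentric shells in a ball give elementary counterexamples.

The difficulty appears as soon as one linearizes. Let $U$ be the restriction of $u$ to the exterior of $D$, let $\La$ be the Dirichlet-to-Neumann map of the Laplacian in $D$, and let $\na_T$ be the tangential gradient. A normal displacement $\xi$ of $\pa D$ leaves the voltage unchanged to first order when
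\begin{equation}\label{lin-intro}
\La(\xi\,\pa_\nu U)-\dv_T(\xi\,\na_TU)=0 \ \mbox{ on } \ \pa D .
\end{equation}
The adjoint of this operator sends a harmonic function $h$ in $D$ to its oblique derivative $\na U\cdot\na h$. Since $\pa_\nu U$ has zero mean, $\na U$ must be tangent to $\pa D$ somewhere. In the plane this does not destroy ellipticity. For $N\ge3$ it does, and solvability then depends on the type of the tangency \cite{Ho,EK}.

In this paper we answer the question in the negative. We use the following notion. Let $D$ be a smooth bounded domain and $v\in C^2(\ol D)$. We say that $D$ is \textit{concave for $v$} if
\begin{equation}\label{concave}
\na_Tv\cdot\na_T(\pa_\nu v)<0 \ \mbox{ on } \ \cE=\{x\in\pa D:\pa_\nu v(x)=0\}.
\end{equation}
Thus, the lines of $\na v$ that are tangent to $\pa D$ touch it from the inside. The name comes from the theory of flows on manifolds with boundary (see \cite{BP}). The \textit{tangency set} $\cE$ is then a closed hypersurface of $\pa D$. If it is diffeomorphic to $\Sp^{N-2}$, we say that $D$ is \textit{simply concave} for $v$. We call a pair $(D,g)$ concave, or simply concave, if $D$ has this property for the restriction to $\ol D$ of the solution of \eqref{direct}.

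We give the set of inclusions the $C^\infty$ topology. The inclusions near $D$ are those bounded by $\{p+\eta(p)\,\nu(p):p\in\pa D\}$, with $\eta$ near $0$ in $C^\infty(\pa D)$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $N\ge3$.
\begin{itemize}
\item[(i)] Let $(D,g)$ be a concave pair with tangency set $\cE$, and let $\pa D$ be real-analytic. Then there are a neighborhood $\cN$ of $D$, an open neighborhood $\cP$ of the origin in $C^\infty(\cE)\times\RR$, and a homeomorphism
$$
\cP\ni(\psi,\la)\longmapsto D_{\psi,\la}\in\{D'\in\cN: M_g(D')=M_g(D)\}
$$
with $D_{0,0}=D$. The surface $\pa D_{\psi,\la}$ is the image of an embedding of $\pa D$ that depends smoothly on $(\psi,\la)$.
\item[(ii)] There is an open and dense set $\cG\subset L^2_\diamond(\pa\Om)$ such that every $g\in\cG$ belongs to a simply concave pair $(D,g)$, with $\pa D$ real-analytic and $\ol D$ diffeomorphic to a closed ball.
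\item[(iii)] For every inclusion $D_*$ and every $\de>0$, there is a simply concave pair $(D,g)$ such that $D\subset D_*$, $|D_*\setminus D|<\de$, $\pa D$ is real-analytic, and $\ol D$ is diffeomorphic to $\ol{D_*}$.
\end{itemize}
In particular, for every $g\in\cG$ there is an infinite-dimensional smooth family of distinct inclusions, each diffeomorphic to a ball, on which $M_g$ is constant.
\end{thm}

There is no restriction on $\Om$ or on $k$. The examples are not accidental, since \eqref{concave} is an open condition. They cannot occur in the plane. Indeed, for $N=2$ and $v$ harmonic, the function $(v_{x_1}-iv_{x_2})(\nu_1+i\nu_2)$ has positive winding number along $\pa D$ by the argument principle, while \eqref{concave} says that it crosses the imaginary axis only clockwise. We do not claim that the other members of the family in (i) are analytic.

The proof of (i) separates two kinds of deformations. The function $\psi$ moves the envelope of the current lines that graze the interface. The remaining deformation slides the points of the interface along the current lines, so that $\xi$ in \eqref{lin-intro} acquires a factor $t$ vanishing on $\cE$. The resulting operator degenerates on $\cE$, but \eqref{concave} makes it positive there. Its inverse loses no derivatives and gains half a derivative after multiplication by $t$. A factor vanishing on the tangency set is used, both as a weight and as a divisor, by Kan, Magnanini and Onodera \cite{KMO} for symmetric solutions of the Backus problem. The energy method and the regularization that we apply to the degenerate operator follow Kohn and Nirenberg \cite{KN}. The nonlinear step relies on Hamilton's version of the Nash--Moser theorem \cite{Ha}.

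In Section \ref{sec:concave} we construct concave domains. In Section \ref{sec:reduction} we rewrite the inverse problem as an equation on the interface and linearize it. The linearized operator is inverted in Section \ref{sec:estimates}, and Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Construction of concave domains}\label{sec:concave}

From now on $N\ge3$. In this section we first construct concave domains for harmonic functions, and then for solutions of the conductivity equation.

\subsection{Preliminary facts}
Let $D\Subset D'$ be smooth bounded domains and let $u\in H^1(D')$ solve $\dv(\sigma_D\na u)=0$. Then $u$ is smooth up to $\pa D$ from either side, and
\begin{equation}\label{transmission}
\|\na u\|_{C^1(\ol D)}\le C\,\|\na u\|_{L^2(D')},\qquad C=C(D,D',k).
\end{equation}
If $\pa D$ is real-analytic, the restrictions of $u$ to the two sides extend harmonically across $\pa D$. These facts follow from the boundary regularity theory for elliptic systems, after flattening $\pa D$ and reflecting one side onto the other; see \cite[Chapter 6]{Mo} and \cite{KNS}.

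By compactness, \eqref{concave} persists under $C^2$-small perturbations of $v$ and $\pa D$. So does the diffeomorphism type of $\cE$, because $0$ is a regular value of $\pa_\nu v$. Also, \eqref{concave} is unchanged when $v$ is multiplied by a non-zero constant.

\subsection{Concave domains for harmonic functions}

\begin{prop}\label{prop:tunnel}
Let $D_*$ be a bounded domain with smooth connected boundary and let $\de>0$. There are a domain $D\Subset D_*$ with real-analytic boundary and a function $v$, harmonic near $\ol D$, such that $\ol D$ is diffeomorphic to $\ol{D_*}$, $|D_*\setminus D|<\de$, and $D$ is simply concave for $v$.
\end{prop}

Concavity is easy to obtain for a domain with cavities. The next lemma allows us to connect the cavities with the exterior. It is here that $N\ge3$ is essential.

\begin{lem}\label{lem:thin}
Let $G$ be a smooth bounded domain, and let $c\subset\ol G$ be a finite union of disjoint smooth simple arcs that meet $\pa G$ only at their endpoints. Let $G_j\subset G$ be smooth domains such that $\ol{G_j}\cap c=\emptyset$ and $G\setminus G_j$ lies within distance $1/j$ of $c$. Let $f\in C^\infty(\pa G)$ have zero mean and vanish near $c$. Denote by $v$ and $v_j$ (for large $j$) harmonic functions in $G$ and $G_j$ with Neumann datum $f$, where $f$ is extended by zero to $\pa G_j\setminus\pa G$. Then $\na v_j\to\na v$ uniformly on compact subsets of $\ol G\setminus c$.
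\end{lem}

\begin{proof}
Fix $j_0$ such that $G_{j_0}$ coincides with $G$ near the support of $f$. For large $j$ we have $G_{j_0}\subset G_j$, and we normalize $v_j$ to have zero mean in $G_{j_0}$. The trace and Poincar\'e inequalities in $G_{j_0}$ give
$$
\|\na v_j\|^2_{L^2(G_j)}=\int_{\pa G}f\,v_j\,dS\le C\,\|\na v_j\|_{L^2(G_j)},
$$
so the energies are bounded. The set $G\setminus c$ is connected. Hence, by the local estimates for the Neumann problem, every subsequence of $v_j$ has a further subsequence that converges, with all derivatives, on compact subsets of $\ol G\setminus c$. Let $v_\infty$ be the limit. The fields $\chi_{G_j}\na v_j$ converge weakly in $L^2(G)$ to $\na v_\infty$, and therefore
$$
\int_G\na v_\infty\cdot\na\varphi\,dx=\int_{\pa G}f\,\varphi\,dS \ \mbox{ for all } \ \varphi\in C^\infty(\ol G).
$$
As $N\ge3$, almost every line parallel to a coordinate axis misses $c$. Thus the truncations of $v_\infty$ belong to $H^1(G)$, and the Poincar\'e inequality shows that $v_\infty\in H^1(G)$. By uniqueness for the Neumann problem, $\na v_\infty=\na v$.
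\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tunnel}]
(i) Let $-v_0$ be the positive Green's function of $D_*$ with pole at a point $q_0$. By Hopf's lemma, $\pa_\nu v_0>0$ on $\pa D_*$. Choose $q_1\in D_*\setminus\{q_0\}$ with $e=\na v_0(q_1)\ne0$. Let $K_0$ and $K_1$ be the closed balls of a small radius $r$ centered at $q_0$ and $q_1$, and set
$$
G=D_*\setminus(K_0\cup K_1).
$$
Let $\nu$ be the exterior normal of $G$. For small $r$, we have $\pa_\nu v_0<0$ on $\pa K_0$. At the point $q_1+r\theta$ of $\pa K_1$, we have $\nu=-\theta$ and
$$
\pa_\nu v_0=-e\cdot\theta+O(r) \ \mbox{ in } \ C^1(\Sp^{N-1}),\qquad
r\,\na_Tv_0\cdot\na_T(\pa_\nu v_0)=(e\cdot\theta)^2-|e|^2+O(r).
$$
Hence, for small $r$, $G$ is simply concave for $v_0$ and $|D_*\setminus G|<\de/2$. The tangency set $\cE$ divides $\pa K_1$ into two caps $C_+$ and $C_-$, on which $\pa_\nu v_0$ is positive and negative, respectively.

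(ii) Choose two disjoint smooth simple arcs in $\ol G$ that meet $\pa G$ orthogonally and only at their endpoints. The arc $c_+$ joins $C_+$ to $\pa D_*$, and the arc $c_-$ joins $C_-$ to $\pa K_0$. Notice that $\pa_\nu v_0$ has the same sign at the two ends of each arc. Set $c=c_+\cup c_-$.

We cut off $\pa_\nu v_0$ near the four endpoints, and restore the zero mean by a small correction on another part of $\pa D_*$. This produces $f\in C^\infty(\pa G)$ with zero mean, as close to $\pa_\nu v_0$ in $L^2(\pa G)$ as we please, such that $f=0$ near $c$, $f\,\pa_\nu v_0\ge0$, and $f=\pa_\nu v_0$ in a fixed neighborhood of $\cE$. Let $v_f$ solve the Neumann problem in $G$ with datum $f$. Then $\na v_f-\na v_0$ is small in $L^2(G)$ and, by local regularity, uniformly small on $\cE$. We can therefore fix $f$ so that
\begin{equation}\label{vf}
\na_Tv_f\cdot\na_Tf<0 \ \mbox{ on } \ \cE .
\end{equation}

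(iii) Let $G_j$ be obtained from $G$ by removing thin tubular neighborhoods of $c_+$ and $c_-$ and rounding the corners, as in Lemma \ref{lem:thin}. A ball joined to the boundary by a tube can be retracted along that tube. Retracting first $K_0$ and then $K_1$, we see that $\ol{G_j}$ is diffeomorphic to $\ol{D_*}$.

The set $\pa G_j\setminus\cE$ is the union of two disjoint open sets $\Si_+$ and $\Si_-$. The first consists of the wall of the tube around $c_+$ and of what is left of $C_+$ and $\pa D_*$. The second consists of the wall around $c_-$ and of what is left of $C_-$ and $\pa K_0$. We have $\pm f\ge0$ on $\Si_\pm$. By Lemma \ref{lem:thin}, we can fix $j$ so that $|D_*\setminus G_j|<\de$ and \eqref{vf} holds for the solution $v_j$ of the Neumann problem in $G_j$.

Now take $f_1\in C^\infty(\pa G_j)$ with zero mean and $\pm f_1>0$ on $\Si_\pm$. Let $v$ be harmonic in $G_j$ with Neumann datum $f+\ve f_1$, where $\ve>0$. Then $\pa_\nu v$ vanishes exactly on $\cE$, and \eqref{concave} holds if $\ve$ is small.

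(iv) Write $G_j=\{\varrho<0\}$, with $\varrho$ smooth and $\na\varrho\ne0$ on $\pa G_j$. Set $D=\{x\in G_j:P(x)<0\}$, where $P$ is a polynomial sufficiently close to $\varrho+\ve'$ in $C^2(\ol{G_j})$ and $\ve'>0$ is small. Then $D\Subset G_j$, and $\pa D$ is real-analytic and $C^2$-close to $\pa G_j$. Thus $D$ and $v$ have all the required properties.
\end{proof}

\subsection{Concave domains for the conductivity equation}

\begin{prop}\label{prop:runge}
Let $D$ be as in Proposition \ref{prop:tunnel} and let $p\notin\ol D$. There is a solution $W$ of $\dv(\sigma_D\na W)=0$ in $\RR^N\setminus\{p\}$ such that $\na W\to0$ at infinity and $D$ is simply concave for $W|_{\ol D}$.
\end{prop}

\begin{proof}
By the Cauchy--Kovalevskaya theorem, there is a harmonic function near $\pa D$ with Cauchy data $(v,k\,\pa_\nu v)$. Using it outside $D$ and $v$ inside, we obtain a solution $u_*$ of $\dv(\sigma_D\na u_*)=0$ in a neighborhood of $\ol D$.

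For $h$ harmonic near $\ol D$, let $\cS h$ be the unique solution in the homogeneous space $\dot H^1(\RR^N)$ of
$$
\dv(\sigma_D\na\cS h)=-(k-1)\dv(\chi_D\na h).
$$
Then $\|\na\cS h\|_{L^2(\RR^N)}\le C\|\na h\|_{L^2(D)}$ and $\na\cS h\to0$ at infinity. Moreover, $h+\cS h$ solves the conductivity equation wherever $h$ is harmonic.

Let $u_1\in\dot H^1(\RR^N)$ solve $\Delta u_1=-(k-1)\dv(\chi_D\na u_*)$. Then $h=u_*-u_1$ is harmonic near $\ol D$, and
$$
\dv(\sigma_D\na u_1)=(k-1)\dv\bigl(\chi_D\na(u_1-u_*)\bigr).
$$
Hence $u_1=\cS h$, that is, $u_*=h+\cS h$.

Let $D'\Subset D''$ be two thin tubular enlargements of $D$, with $p\notin\ol{D''}$. The complement of $\ol{D''}$ is connected. By Runge's theorem, $h$ is the uniform limit on $\ol{D''}$ of finite linear combinations $h_j$ of $|x-p|^{2-N}$ and its derivatives. (Indeed, the Newtonian potential of a measure on $\ol{D''}$ that annihilates these functions vanishes off $\ol{D''}$, and so the measure annihilates $h$.) Thus $\na(h_j+\cS h_j)\to\na u_*$ in $L^2(D')$, and in $C^1(\ol D)$ by \eqref{transmission}. We take $W=h_j+\cS h_j$ with $j$ large.
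\end{proof}

\begin{rem}
If $D_*$ is a ball and we take as $\Om$ a thin tubular enlargement of $D$, the current $g=\pa_\nu u_*$ is positive on one topological disc of $\pa\Om$ and negative on the complementary one. Hence a sign pattern as simple as those used in the plane does not exclude concavity.
\end{rem}

\section{Reduction to an equation on the interface}\label{sec:reduction}

In this section and the next, $(D,g)$ is a fixed concave pair and $\Si=\pa D$ is real-analytic. We denote by $U$ the harmonic extension of $u|_{\Om\setminus D}$ across $\Si$, and by $\Phi_\tau$ the local flow of $V=\na U$. On $\Si$ we have $\na_TU=\na_Tu$ and $\pa_\nu U=k\,\pa_\nu(u|_{\ol D})$. Therefore \eqref{concave} holds with $v=U$. The set $\cE$ is not empty, since $\pa_\nu U$ has zero mean on $\Si$.

The symbols $\dv$, $\langle\cdot,\cdot\rangle$ and $m(\cdot)$ will denote the divergence, the $L^2$ product and the mean value on $\Si$, all taken with respect to its surface measure $dS$.

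\subsection{The nonlinear operator $F$}
Let $X:\Si\to\RR^N$ be a smooth map close to the identity. With a fixed cut-off function $\vartheta_0$, equal to $1$ near $0$, the formula
$$
\tilde X(p+z\,\nu(p))=p+z\,\nu(p)+\vartheta_0(z)\,(X(p)-p)
$$
extends $X$ to a diffeomorphism of $\RR^N$ that is the identity away from $\Si$. The inclusion $D_X=\tilde X(D)$ is bounded by $X(\Si)$. Let $\nu_X$ be its exterior normal and let $J$ be the surface Jacobian of $X$.

For $\phi\in C^\infty(\Si)$, let $h$ be the harmonic function in $D_X$ with $h\circ X=\phi$, and put
$$
\La\phi=J\,(\na h\cdot\nu_X)\circ X .
$$
Equivalently, $\La\phi=\nu\cdot A\na H\phi$ on $\Si$, where
\begin{equation}\label{pullback}
A=\det(D\tilde X)\,(D\tilde X)^{-1}(D\tilde X)^{-T},\qquad
\dv(A\na H\phi)=0 \mbox{ in } D,\quad H\phi=\phi \mbox{ on } \Si .
\end{equation}
In \eqref{pullback} the divergence is the Euclidean one. The operator $\La$ is symmetric and non-negative. It is a pseudodifferential operator of order one with positive principal symbol. We also define
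$$
a=J\,(V\cdot\nu_X)\circ X,\qquad F(X)=k\,\La(U\circ X)-a,
$$
and we denote by $Y$ the vector field on $\Si$ that $X$ maps to the tangential part of $V$. All these objects depend on $X$.

\begin{lem}\label{lem:reduction}
For $X$ close to the identity, $m(F(X))=0$. Moreover, $M_g(D_X)=M_g(D)$ if and only if $F(X)=0$.
\end{lem}

\begin{proof}
Every function in the range of $\La$ has zero mean. The integral of $a$ is the flux of $V$ through $X(\Si)$. It equals the flux through $\Si$, which is zero.

Suppose that $M_g(D_X)=M_g(D)$. Then $U$ and the potential of $D_X$ have the same Cauchy data on $\pa\Om$, so they agree in the connected set $\Om\setminus\ol{D_X}$. The transmission conditions on $\pa D_X$ give $F(X)=0$. Conversely, if $F(X)=0$, the continuous function that equals $U$ outside $D_X$ and is harmonic in $D_X$ solves \eqref{direct} for the inclusion $D_X$.
\end{proof}

\subsection{Deformations along the current lines}
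By \eqref{concave}, at the points of $\cE$ the field $V$ is tangent to $\Si$ and transversal to $\cE$. Hence
$$
(y,z,\tau)\longmapsto\Phi_\tau(y+z\,\nu(y)),\qquad y\in\cE,
$$
defines coordinates in a neighborhood of $\cE$ in $\RR^N$, in which $V=\pa_\tau$. For $|\tau|\le4r$, with $r$ small, $D$ is given in these coordinates by $z<\zeta(y,\tau)$. The function $\pa_\nu U$ is a negative multiple of $\zeta_\tau$. So, by \eqref{concave} and after reducing $r$,
$$
\zeta(y,0)=\zeta_\tau(y,0)=0,\qquad \zeta_{\tau\tau}>0 .
$$
We use $(y,\tau)$ as coordinates on $\Si$ near $\cE$.

Let $\vartheta\in C_c^\infty(-3r,3r)$ be equal to $1$ on $[-2r,2r]$. For a small $\psi\in C^\infty(\cE)$, let $X_\psi$ send the point $(y,\tau)$ of $\Si$ to $(y,\zeta(y,\tau)+\vartheta(\tau)\psi(y),\tau)$, and let it be the identity on the rest of $\Si$. For a small $\om\in C^\infty(\Si)$, we set
$$
X_{\psi,\om}(p)=\Phi_{\om(p)}(X_\psi(p)),\qquad p\in\Si .
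$$
In particular,
\begin{equation}\label{Xlocal}
X_{\psi,\om}(y,\tau)=\bigl(y,\ \zeta(y,\tau)+\psi(y),\ \tau+\om(y,\tau)\bigr) \ \mbox{ for } \ |\tau|\le2r .
\end{equation}

\begin{lem}\label{lem:chart}
The map $(\psi,\om)\mapsto D_{X_{\psi,\om}}$ is a homeomorphism of a neighborhood of the origin in $C^\infty(\cE)\times C^\infty(\Si)$ onto a neighborhood of $D$.
\end{lem}

\begin{proof}
The map is continuous, and we construct its inverse. If $D'$ is close to $D$, then near $\cE$ its boundary is a graph $z=\zeta'(y,\tau)$, with $\zeta'$ close to $\zeta$. The function $\zeta'(y,\cdot)$ has a unique minimum point $\tau'(y)$, which is small and smooth in $y$. We put $\psi(y)=\zeta'(y,\tau'(y))$. By Taylor's formula, $\zeta'-\psi=(S')^2$, where
$$
S'(y,\tau)=(\tau-\tau')\Bigl[\int_0^1(1-\theta)\,\zeta'_{\tau\tau}\bigl(y,\tau'+\theta(\tau-\tau')\bigr)\,d\theta\Bigr]^{1/2}.
$$
In the same way $\zeta=S^2$, where $S_\tau>0$, and $S'$ is close to $S$. Thus the equation
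$$
S'(y,\tau+\om)=S(y,\tau)
$$
defines a small smooth function $\om$ for $|\tau|<2r$. By \eqref{Xlocal}, $X_{\psi,\om}$ maps this part of $\Si$ into $\pa D'$.

Outside $\{|\tau|<r\}$, the field $V$ is uniformly transversal to $\Si$. There we define $\om(p)$ as the unique small time at which the trajectory through $X_\psi(p)$ meets $\pa D'$. The two definitions agree where both apply. The embedding $X_{\psi,\om}$ then maps $\Si$ into $\pa D'$, and onto it by connectedness.

By the implicit function theorem, $(\psi,\om)$ depends continuously on $D'$. Finally, \eqref{Xlocal} shows that this procedure, applied to $D_{X_{\psi,\om}}$, gives back $(\psi,\om)$.
\end{proof}

The advantage of these deformations is that the tangency set stays fixed on $\Si$. Indeed, for $X=X_{\psi,\om}$, \eqref{Xlocal} gives $\pa_\tau X=(1+\om_\tau)\,V\circ X$ on $\cE$, so that
\begin{equation}\label{onE}
a=0 \ \mbox{ and } \ Y=(1+\om_\tau)^{-1}\pa_\tau \ \mbox{ on } \ \cE .
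\end{equation}
Fix $t\in C^\infty(\Si)$, equal to $\tau$ near $\cE$, such that $t\,\pa_\nu U<0$ on $\Si\setminus\cE$. If a smooth function $f$ vanishes on $\cE$, then near $\cE$ we have $f/t=\int_0^1f_\tau(y,\theta\tau)\,d\theta$. Hence, as in \cite[Lemma 4.2]{KMO},
\begin{equation}\label{division}
|f/t|_j\le C\,|f|_{j+1},
\end{equation}
where $|\cdot|_j$ is the $C^j$ norm. We can therefore define the smooth objects
$$
\alpha=-a/t,\qquad \rho=\alpha^2J^{-2},\qquad B=\alpha\rho^{-1}Y,\qquad \beta=Bt .
$$
By \eqref{concave}, $\alpha>0$ on $\Si$ when $(\psi,\om)=(0,0)$. We fix an open convex neighborhood $\cU$ of the origin in $C^\infty(\cE)\times C^\infty(\Si)$, which will be reduced finitely many times. We require that Lemmas \ref{lem:reduction} and \ref{lem:chart} apply in $\cU$, that $A$ is uniformly elliptic, and that $\alpha$ and $J$ are bounded away from zero. By \eqref{onE}, we can also require that, for a constant $c_0$,
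\begin{equation}\label{B}
B=\beta\,\pa_\tau \ \mbox{ and } \ \beta\ge c_0>0 \ \mbox{ on } \ \cE .
\end{equation}

\subsection{The linearized operator}
For $X=X_{\psi,\om}$, we set
$$
\cL\xi=\La(J^{-2}a\,\xi)-\dv(\xi\,Y),\qquad Qw=\La(t^2w)+\dv(t\,w\,B).
$$
These operators are related by
\begin{equation}\label{LQ}
\cL(a\,w)=Q(\rho\,w).
\end{equation}

\begin{prop}\label{prop:linearization}
The derivative of $F=F(X_{\psi,\om})$ with respect to $\om$ is
$$
D_\om F\,[w]=(k-1)\,Q(\rho\,w)-\cL(F\,w).
$$
\end{prop}

\begin{proof}
The variation of $X$ is $\dot X=w\,V\circ X$. Let $G$ be a fixed divergence-free field, and write $G_\nu$ and $G_T$ for its normal and tangential parts on $X(\Si)$. Cartan's formula, applied to the closed form $\iota_G(dx_1\wedge\dots\wedge dx_N)$, shows that the variation of the flux density $J\,G_\nu\circ X$ is
\begin{equation}\label{cartan}
J\,\Bigl[\dv_{X(\Si)}\bigl(G_\nu\,\dot X_T-\dot X_\nu\,G_T\bigr)\Bigr]\circ X .
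\end{equation}
For $G=V$ this vanishes. Hence $a$ does not depend on $\om$.

Let $v$ be the harmonic function in $D_X$ that equals $U$ on $\pa D_X$, and let $b$ be the normal component of $V-\na v$, composed with $X$. The definition of $F$ gives
$$
k\,J\,b=(k-1)\,a-F .
$$
The tangential parts of $V$ and $\na v$ coincide. Differentiating the identity $v\circ X=U\circ X$, we find that the variation $\dot v$ of $v$ is the harmonic function with
$$
\dot v\circ X=\dot X\cdot(V-\na v)\circ X=J^{-1}a\,b\,w .
$$
For $G=\na v$, the expression \eqref{cartan} equals $-\dv(J\,b\,w\,Y)$. Therefore the variation of $\La(U\circ X)=J\,(\na v\cdot\nu_X)\circ X$ is
$$
\La(J^{-1}a\,b\,w)-\dv(J\,b\,w\,Y)=\cL(J\,b\,w).
$$
We multiply by $k$ and use \eqref{LQ}.
\end{proof}

\subsection{Tameness}\label{sub:tame}
We use the terminology of \cite{Ha}. The spaces of smooth functions on compact manifolds, $\RR$, and their products are tame Fr\'echet spaces. A continuous map $P$ between them is \textit{tame} if, near each point, there is an integer $d$ such that $\|P(f)\|_s\le C_s(1+\|f\|_{s+d})$ for all large $s$. It is \textit{smooth tame} if it is smooth and all its derivatives are tame. Nonlinear differential operators and compositions of smooth tame maps are smooth tame \cite[II.2]{Ha}. So is the solution of an elliptic Dirichlet problem, as a function of the coefficients and the data \cite[II.3.3]{Ha}. By \eqref{pullback} and \eqref{division}, it follows that $F$, $\rho$, $\cL\xi$ and $Qw$ are smooth tame functions of $(\psi,\om)\in\cU$, $\xi$ and $w$.

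\section{Weighted estimates for the linearized operator}\label{sec:estimates}

We write $\|\cdot\|_s$ for the norm of $H^s(\Si)$, and fix an integer $s_0>(N+3)/2$. Then $H^{s_0}(\Si)$ is compactly embedded in $C^2(\Si)$. We also set
$$
\mu_j=1+|\psi|_{j+2}+|\om|_{j+2},\qquad Tw=Q(\rho\,w)+m(w),
$$
and we assume that $\mu_3\le2$ in $\cU$. The aim of this section is the following result.

\begin{thm}\label{thm:inverse}
If $\cU$ is small enough, $T$ is a bijection of $C^\infty(\Si)$ for every $(\psi,\om)\in\cU$. For all integers $s\ge s_0$,
\begin{equation}\label{inverse}
\|T^{-1}f\|_1\le C\,\|f\|_{s_0},\qquad
\|T^{-1}f\|_s\le C_s\bigl(\|f\|_s+\mu_{s+1}\|f\|_{s_0}\bigr).
\end{equation}
Moreover, the map $(\psi,\om,f)\mapsto T^{-1}f$ is smooth tame.
\end{thm}

Unless we say otherwise, constants may depend on the order of the norms involved, but not on $(\psi,\om)\in\cU$. By \eqref{division} and the usual estimates for products and compositions, the $C^j$ norms of $A$, $B$, $\rho$ and $\rho^{-1}$ are at most $C\mu_j$. We shall often use the interpolation inequality
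\begin{equation}\label{interpolation}
\mu_j\|f\|_l\le C\bigl(\mu_{j_0}\|f\|_{j+l-j_0}+\mu_{j+l-l_0}\|f\|_{l_0}\bigr),\qquad j\ge j_0,\ l\ge l_0 .
\end{equation}
It follows from the logarithmic convexity of the norms, and it holds also for the Sobolev norms $\|\cdot\|_{l,D}$ in $D$. Differentiating \eqref{pullback}, and using the $H^2$ estimate, \eqref{interpolation} and induction, one obtains the standard bound
\begin{equation}\label{elliptic}
\|H\phi\|_{l,D}\le C\bigl(\|\phi\|_{l-1/2}+\mu_l\|\phi\|_{1/2}\bigr),\qquad l=1,2,\dots
\end{equation}

Fix smooth vector fields $Z_0,\dots,Z_n$ that span every tangent space of $\Si$, such that $Z_0=\pa_\tau$ near $\cE$ and $Z_1,\dots,Z_n$ are tangent to $\cE$. For $I=(i_1,\dots,i_s)$, we write $Z^I=Z_{i_1}\cdots Z_{i_s}$ and $|I|=s$.

\begin{lem}\label{lem:commutators}
For $\phi\in C^\infty(\Si)$, we have
\begin{equation}\label{basic}
\|\La\phi\|_0\le C\|\phi\|_1,\qquad \|[\La,t]\phi\|_0\le C\|\phi\|_0,\qquad
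\langle\La\phi,\phi\rangle\ge c\,\|\phi\|_{1/2}^2-C\|\phi\|_0^2,
\end{equation}
with $c>0$. If $|I|=s\ge2$ and $\de>0$, then
\begin{equation}\label{commutator}
\|[Z^I,\La]\phi\|_0\le\de\,\|\phi\|_{s+1/2}+C_\de\bigl(\|\phi\|_{s-1/2}+\mu_{s+1}\|\phi\|_{1/2}\bigr).
\end{equation}
\end{lem}

\begin{proof}
Extend $t$, $\nu$ and the fields $Z_i$ smoothly to $\ol D$. Let $P$ be the elliptic operator in \eqref{pullback}, and set $\pa_A=\nu\cdot A\na$.

The identity $\langle\La\phi,\phi'\rangle=\int_DA\na H\phi\cdot\na H\phi'\,dx$ gives the third inequality in \eqref{basic}. It also shows that $\La$ is bounded from $H^{1/2}$ to $H^{-1/2}$. By the $H^2$ estimate, $\La$ is bounded from $H^{3/2}$ to $H^{1/2}$, and the first inequality follows by interpolation.

The function $f=H(t\phi)-t\,H\phi$ vanishes on $\Si$, and $\|Pf\|_{0,D}\le C\|\phi\|_{1/2}$. Since $[\La,t]\phi=\pa_Af+\phi\,\pa_At$, the operator $[\La,t]$ is bounded on $H^{1/2}$. It is antisymmetric, so it is bounded on $H^{-1/2}$, and hence on $L^2$.

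To prove \eqref{commutator}, put $h=H\phi$ and $f=Z^Ih-H(Z^I\phi)$. Then $f=0$ on $\Si$, $Pf=[P,Z^I]h$, and $[Z^I,\La]\phi$ is the trace of
$$
f_1=\pa_Af+[Z^I,\pa_A]h .
$$
The commutator $[P,Z^I]$ has order $s+1$, and the coefficients of its terms of order $l\ge1$ contain at most $s+2-l$ derivatives of $A$. Similarly, $[Z^I,\pa_A]$ has order $s$, and its terms of order $l\ge1$ contain at most $s+1-l$ derivatives of $A$. Neither has terms of order zero. Thus \eqref{interpolation} gives, for $j=0,1$,
$$
\|Pf\|_{j-1,D}+\|[Z^I,\pa_A]h\|_{j,D}\le C\bigl(\|h\|_{s+j,D}+\mu_{s+1}\|h\|_{1,D}\bigr).
$$
For $j=0$, we have integrated by parts once in the terms of order $s+1$. Now $\|f\|_{j+1,D}\le C\|Pf\|_{j-1,D}$, so \eqref{elliptic} yields
$$
\|f_1\|_{j,D}\le C\bigl(\|\phi\|_{s+j-1/2}+\mu_{s+1}\|\phi\|_{1/2}\bigr),\qquad j=0,1 .
$$
We conclude by the trace inequality $\|f_1\|_{L^2(\Si)}\le\de\|f_1\|_{1,D}+C_\de\|f_1\|_{0,D}$.
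\end{proof}

We can now prove the weighted estimate, in which concavity enters through \eqref{B}. We include the regularized operator $Q_\ve=Q+\ve\La$.

\begin{prop}\label{prop:weighted}
Let $s\ge2$ be an integer and let $(\psi,\om)\in\cU$. There is $\ve_0=\ve_0(s,\psi,\om)>0$ such that
\begin{equation}\label{weighted}
\|w\|_s+\|t\,w\|_{s+1/2}\le C\bigl(\|Q_\ve w\|_s+\mu_{s+1}\|w\|_1\bigr)
\end{equation}
for all $w\in C^\infty(\Si)$ and $0\le\ve\le\ve_0$.
\end{prop}

\begin{proof}
Let $E$ be the left-hand side of \eqref{weighted}, and set
$$
\cR=\|w\|_{s-1/2}+\mu_{s+1}\|w\|_1,\qquad \cR_1=\|t\,w\|_s+\cR .
$$
By interpolation, $\cR_1\le\de E+C_\de\cR$ for every $\de>0$. Any derivative of $w$ of order $s$, multiplied by $t$, has $L^2$ norm at most $C\cR_1$. In what follows $|I|=s$ and $w_I=Z^Iw$.

(i) We start with the term $\dv(t\,w\,B)=tBw+(\beta+t\dv B)\,w$. We have
$$
[Z_i,tB]=(Z_it)\,B+t\,[Z_i,B].
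$$
On $\cE$, this field equals $\beta Z_0$ if $i=0$, by \eqref{B}, and it vanishes if $i\ge1$. So, by \eqref{division},
$$
[Z_0,tB]=\beta Z_0+tB_0,\qquad [Z_i,tB]=tB_i \ \mbox{ for } \ i\ge1,
$$
where the $B_i$ are smooth, uniformly bounded vector fields. Let $n_I$ be the number of zeros in $I$. Commuting $tB$ with the factors of $Z^I$ one at a time, we obtain
$$
Z^I\dv(t\,w\,B)=tBw_I+(n_I+1)\,\beta\,w_I+e_I .
$$
The error $e_I$ contains terms of order $s$ in $w$, whose coefficients are bounded by $C|t|$. Its other terms have order $s-j$, with $1\le j\le s$, and coefficients bounded by $C\mu_{j+1}$. Hence $\|e_I\|_0\le C\cR_1$ by \eqref{interpolation}.

An integration by parts gives
$$
\langle tBw_I,w_I\rangle=-\frac12\int_\Si(\beta+t\dv B)\,w_I^2\,dS .
$$
By \eqref{B}, $\beta\ge c_0-C|t|$ on $\Si$. Since $n_I+1-\frac12\ge\frac12$, we arrive at
\begin{equation}\label{transport}
\langle Z^I\dv(t\,w\,B),w_I\rangle\ge\frac{c_0}2\,\|w_I\|_0^2-C\,\cR_1E .
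\end{equation}

(ii) For the other term of $Q$, we write
$$
Z^I\La(t^2w)=t\,\La(t\,w_I)+[\La,t](t\,w_I)+\La\bigl([Z^I,t^2]w\bigr)+[Z^I,\La](t^2w).
$$
The operator $[Z^I,t^2]$ has order $s-1$, and its leading coefficients are multiples of $t$. Thus $\|[Z^I,t^2]w\|_1\le C\cR_1$. By \eqref{basic}, the second and third summands have $L^2$ norm at most $C\cR_1$. By \eqref{commutator}, the fourth has $L^2$ norm at most $\de E+C_\de\cR$. Using the last inequality of \eqref{basic} for the first summand, we get
\begin{equation}\label{diffusion}
\langle Z^I\La(t^2w),w_I\rangle\ge c\,\|t\,w_I\|_{1/2}^2-(C\cR_1+\de E+C_\de\cR)\,E .
\end{equation}

(iii) For fixed $(\psi,\om)$, the commutator $[Z^I,\La]$ is a pseudodifferential operator of order $s$. As $\La\ge0$, it follows that
\begin{equation}\label{viscous}
\ve\,\langle Z^I\La w,w_I\rangle\ge-\ve\,C'E^2,
\end{equation}
where $C'$ may depend on $(\psi,\om)$.

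(iv) The fields $Z_i$ span the tangent spaces, and $[Z^I,t]$ has order $s-1$. Therefore
$$
E^2\le C\sum_{|I|=s}\bigl(\|w_I\|_0^2+\|t\,w_I\|_{1/2}^2\bigr)+C\,\cR^2 .
$$
We add \eqref{transport}, \eqref{diffusion} and \eqref{viscous}, and sum over $I$. Choosing first $\de$ and then $\ve_0$ small, we find that
$$
E^2\le C\bigl(\|Q_\ve w\|_s+\cR\bigr)E+C\,\cR^2 .
$$
Hence $E\le C(\|Q_\ve w\|_s+\cR)$. The inequality $\|w\|_{s-1/2}\le\de\|w\|_s+C_\de\|w\|_1$ now gives \eqref{weighted}.
\end{proof}

The lower order term in \eqref{weighted} will be removed by the next lemma. Its proof is the usual argument for Kato's inequality.

\begin{lem}\label{lem:sign}
If $\ve\ge0$, $w\in C^2(\Si)$ and $Q_\ve w=0$, then $w\ge0$ on $\Si$ or $w\le0$ on $\Si$.
\end{lem}

\begin{proof}
Set $\phi=(t^2+\ve)\,w$. The sets $\{w>0\}$ and $\{\phi>0\}$ differ by a null set. Since $w^+$ is Lipschitz continuous,
$$
\int_{\{\phi>0\}}\La\phi\,dS=-\int_{\{w>0\}}\dv(t\,w\,B)\,dS=-\int_\Si\dv(t\,w^+B)\,dS=0 .
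$$
Let $h\in C^1(\ol{D_X})$ be the harmonic function with $h\circ X=\phi$. Take smooth convex functions $\gamma_j$ on $\RR$, vanishing on $(-\infty,0]$, with $0\le\gamma_j'\le1$ and $\gamma_j'\to1$ on $(0,\infty)$. Then $\Delta\gamma_j(h)\ge0$, and
$$
\int_{D_X}\Delta\gamma_j(h)\,dx=\int_\Si\gamma_j'(\phi)\,\La\phi\,dS\to0 .
$$
Hence $h^+=\lim\gamma_j(h)$ is harmonic. By the strong maximum principle, either $h^+\equiv0$ or $h>0$ in $D_X$. Thus $\phi$ does not change sign, and neither does $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
Put $T_\ve w=Q_\ve(\rho\,w)+m(w)$. Applying \eqref{weighted} to $\rho\,w$, and using \eqref{interpolation} for the multiplication by $\rho^{-1}$, we get
\begin{equation}\label{Teps}
\|w\|_s\le C\bigl(\|T_\ve w\|_s+\mu_{s+1}\|w\|_1\bigr),\qquad 0\le\ve\le\ve_0(s,\psi,\om).
\end{equation}

(i) For every $\ve\ge0$, $T_\ve$ is injective on $C^2(\Si)$. Indeed, the functions in the range of $Q_\ve$ have zero mean. So $T_\ve w=0$ implies $m(w)=0$ and $Q_\ve(\rho\,w)=0$. By Lemma \ref{lem:sign}, $w=0$.

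(ii) If $\cU$ is small enough, then $\|w\|_1\le C\|Tw\|_{s_0}$ for all smooth $w$. Otherwise, there would be $(\psi_j,\om_j)\to(0,0)$ and $w_j$ with $\|w_j\|_1=1$, such that $Tw_j$, computed at $(\psi_j,\om_j)$, tends to zero in $H^{s_0}$. By \eqref{Teps}, the $w_j$ are bounded in $H^{s_0}$. A subsequence converges in $C^2$ to a non-zero solution of $Tw=0$ at $(0,0)$, which contradicts (i).

(iii) We show that $T$ is onto. Fix $(\psi,\om)\in\cU$, $f\in C^\infty(\Si)$ and $s\ge s_0$. For $\ve>0$, $T_\ve$ is a pseudodifferential operator of order one whose principal symbol has positive real part. It is therefore elliptic, and homotopic through elliptic operators to the symmetric operator $\La$. Its index is thus zero and, by (i), there is a smooth $w_\ve$ with $T_\ve w_\ve=f$.

The norms $\|w_\ve\|_1$ stay bounded as $\ve\to0$. If they did not, then by \eqref{Teps} a subsequence of $w_\ve/\|w_\ve\|_1$ would converge in $C^2$ to a non-zero element of the kernel of $T$. Hence $w_\ve$ is bounded in $H^s$, and a weak limit $w\in H^s$ solves $Tw=f$. By (i), $w$ does not depend on $s$, so it is smooth.

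(iv) The bounds \eqref{inverse} follow from (ii) and \eqref{Teps}. If $T$ and $T'$ correspond to two points of $\cU$, then
$$
(T')^{-1}f'-T^{-1}f=(T')^{-1}\bigl[f'-f+(T-T')\,T^{-1}f\bigr].
$$
Together with \eqref{inverse}, this shows that $(\psi,\om,f)\mapsto T^{-1}f$ is continuous and tame. By \cite[Theorem II.3.1.1]{Ha}, if a smooth tame family of linear maps has a continuous and tame family of inverses, then the family of inverses is smooth tame. This completes the proof.
\end{proof}

\section{Families of inclusions with the same voltage}\label{sec:proof}

We now solve the nonlinear equation and prove Theorem \ref{thm:main}.

\subsection{Solution of the nonlinear equation}
In the setting of Sections \ref{sec:reduction} and \ref{sec:estimates}, we define
$$
\cA(\psi,\la,\om)=\frac1{k-1}\,F(X_{\psi,\om})+m(\om)-\la,\qquad(\psi,\om)\in\cU,\ \la\in\RR .
$$
Since $F$ has zero mean, $\cA=0$ if and only if $F(X_{\psi,\om})=0$ and $m(\om)=\la$. Also, $F=(k-1)(\cA-m(\cA))$. Thus Proposition \ref{prop:linearization} reads
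\begin{equation}\label{DA}
D_\om\cA\,[w]=Tw-\cL\bigl((\cA-m(\cA))\,w\bigr).
\end{equation}

\begin{prop}\label{prop:solution}
If $\cU$ is small enough, there are an open neighborhood $\cP$ of the origin in $C^\infty(\cE)\times\RR$ and a smooth map $\Theta:\cP\to C^\infty(\Si)$ with the following property. For $(\psi,\la)\in\cP$, the function $\om=\Theta(\psi,\la)$ is the unique solution of $\cA(\psi,\la,\om)=0$ with $(\psi,\om)\in\cU$.
\end{prop}

We shall use the implicit function theorem with quadratic error.

\begin{thm}[{\cite[Theorem III.3.3.1]{Ha}}]\label{thm:hamilton}
Let $E_1,E_2,E_3$ be tame Fr\'echet spaces, let $\cO$ be an open neighborhood of the origin in $E_1\times E_2$, and let $\cA:\cO\to E_3$ be smooth tame, with $\cA(0,0)=0$. Assume that there are smooth tame maps $R:\cO\times E_3\to E_2$, linear in the last variable, and $\cK:\cO\times E_3\times E_3\to E_3$, bilinear in the last two, such that
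$$
D_{e_2}\cA(e_1,e_2)\,R(e_1,e_2)f=f+\cK(e_1,e_2)\{\cA(e_1,e_2),f\}
$$
for all $(e_1,e_2)\in\cO$ and $f\in E_3$. Then there is a smooth tame map $\Theta$, defined near the origin of $E_1$, such that $(e_1,\Theta(e_1))\in\cO$ and $\cA(e_1,\Theta(e_1))=0$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:solution}]
We begin with uniqueness. The second derivative $D^2_\om\cA$ is continuous and independent of $\la$. So, after reducing $\cU$, there is an integer $l\ge1$ such that
$$
\|D_\om^2\cA\,[w,w]\|_{s_0}\le C\,\|w\|_l^2 \ \mbox{ in } \ \cU .
$$
Let $\om_1$ and $\om_2$ be two solutions for the same $(\psi,\la)$, and put $w=\om_2-\om_1$. By \eqref{DA}, $D_\om\cA=T$ at $(\psi,\la,\om_1)$. Taylor's formula then gives $\|Tw\|_{s_0}\le C\|w\|_l^2$. By \eqref{inverse} and interpolation,
$$
\|w\|_1\le C\,\|w\|_l^2\le C\,\|w\|_{2l-1}\,\|w\|_1 .
$$
We reduce $\cU$ once more, so that $C\|w\|_{2l-1}<1$ for all such differences. Then $w=0$.

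For existence, we apply Theorem \ref{thm:hamilton} with $e_1=(\psi,\la)$, $e_2=\om$, and $\cO$ defined by $(\psi,\om)\in\cU$. We have $\cA(0,0,0)=0$ by Lemma \ref{lem:reduction}. By \eqref{DA}, we can take
$$
Rf=T^{-1}f,\qquad \cK\{f_1,f_2\}=-\cL\bigl((f_1-m(f_1))\,T^{-1}f_2\bigr).
$$
These maps are smooth tame by Section \ref{sub:tame} and Theorem \ref{thm:inverse}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Let $\cP$ and $\Theta$ be given by Proposition \ref{prop:solution}. By uniqueness, $\Theta(0,0)=0$. The set
$$
\cU'=\{(\psi,\om)\in\cU:(\psi,m(\om))\in\cP\}
$$
is an open neighborhood of the origin. By Lemma \ref{lem:chart}, it corresponds to a neighborhood $\cN$ of $D$.

Let $(\psi,\om)\in\cU'$. By Lemma \ref{lem:reduction} and Proposition \ref{prop:solution}, the inclusion bounded by $X_{\psi,\om}(\Si)$ has voltage $M_g(D)$ if and only if $\om=\Theta(\psi,m(\om))$. Moreover, $m(\Theta(\psi,\la))=\la$ on $\cP$. Hence $(\psi,\la)\mapsto(\psi,\Theta(\psi,\la))$ is a homeomorphism of $\cP$ onto the set of these pairs, with inverse $(\psi,\om)\mapsto(\psi,m(\om))$. We define $D_{\psi,\la}$ as the inclusion bounded by the image of $X_{\psi,\Theta(\psi,\la)}$, and (i) follows.

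(ii) Let $\cG$ be the set of all currents with the stated property. It is open, by \eqref{transmission} and the stability of simple concavity. It remains to approximate a given smooth current $g_0$ by elements of $\cG$.

We may assume that $0\in\pa\Om$ and that the interior normal at $0$ is $e_N=(0,\dots,0,1)$. Apply Propositions \ref{prop:tunnel} and \ref{prop:runge} with a ball $D_*\Subset\{x_N>0\}$ and with $p=-e_N$. We obtain $D\Subset D_*$ and $W$. For small $\ve>0$, we have $\ve\ol{D_*}\subset\Om$, and the distance of $p$ from $\ve^{-1}\ol\Om$ is at least $1/2$. The function $\ve\,W(x/\ve)$ is then, up to a constant, the potential of the inclusion $\ve D$ for the current
$$
g_\ve(x)=\nu(x)\cdot\na W(x/\ve),\qquad x\in\pa\Om .
$$
These currents are uniformly bounded, and they tend to zero at every $x\ne0$. Hence $g_\ve\to0$ in $L^2(\pa\Om)$.

Let $u_0\in C^1(\ol\Om)$ be harmonic with Neumann datum $g_0$, and let $u_\ve$ be the potential of $\ve D$ for the current $g_0$. Testing the two equations with $u_\ve-u_0$, we find that
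$$
\|\na u_\ve-\na u_0\|_{L^2(\Om)}\le C\,\|\na u_0\|_{L^2(\ve D)}\le C\,\ve^{N/2}.
$$
So the gradients of $\tilde u_\ve(x)=\ve^{-1}u_\ve(\ve x)$ are bounded in $L^2(D_*)$ and, by \eqref{transmission}, in $C^1(\ol D)$. We can thus choose $L>0$, independent of $\ve$, such that $D$ is simply concave for $W+L^{-1}\tilde u_\ve$. This means that the pair $(\ve D,\,g_0+L\,g_\ve)$ is simply concave. Therefore $g_0+L\,g_\ve\in\cG$, and these currents converge to $g_0$.

(iii) Apply Proposition \ref{prop:tunnel} to $D_*$ and $\de$, and then Proposition \ref{prop:runge} with $p\notin\ol\Om$. With $g=\pa_\nu W$ on $\pa\Om$, the pair $(D,g)$ has the required properties.
\end{proof}

\end{document}
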